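\documentclass[12pt]{amsart}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}

\title[Hidden subgroups of the symmetric groups]{A single-exponential quantum algorithm for hidden subgroups of the symmetric groups and a factorial lower bound for quantum sieves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hidden subgroup problem in the symmetric group $S_n$ can be solved by a quantum algorithm in time
$$2^{n+o(n)}=(n!)^{o(1)},$$
using quasi-polynomially many coset states and qubits. With polynomially many coset states and qubits it can be solved in time $(n!)^{\varepsilon}$, for every fixed $\varepsilon>0$. This is a superpolynomial speedup over every classical black-box algorithm. We also show that Clebsch--Gordan sieves give no speedup at all: on $S_n\wr\Z_2$ they need $\sqrt{n!}\,e^{-O(\sqrt n\log n)}$ coset states. The previous lower bound, which Moore, Russell and \'Sniady derived from the character estimate of Rattan and \'Sniady, was $e^{\Omega(\sqrt n)}$.
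\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hidden subgroups of the symmetric groups}

A function $f$ on a finite group $G$ \emph{hides} a subgroup $H$ if $f(a)=f(b)$ holds exactly when $aH=bH$. The \emph{hidden subgroup problem} asks for generators of $H$. Evaluating $f$ once on the uniform superposition and discarding the value produces the \emph{coset state}, the density matrix on $\C[G]$ given by
$$\rho_H=\frac{1}{|G|}\sum_{h\in H}U_h,\qquad\text{where } U_g\ket{a}=\ket{ag^{-1}}.$$

For abelian groups the problem can be solved in quantum polynomial time. For dihedral groups Kuperberg's sieve \cite{Kup} solves it in time $|G|^{o(1)}$. Friedl, Ivanyos, Magniez, Santha and Sen \cite{FIMSS} obtained a bound of this form for all solvable groups, and Alagic, Moore and Russell \cite{AMR} obtained one for hidden involutions in powers of a fixed group of a suitable kind.

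The symmetric groups have been a central case from the start, because isomorphism problems for graphs and codes reduce to them. Polynomially many queries always suffice \cite{EHK}, but the natural ways of processing them fail for $S_n$ \cite{MRSch,HMRRS,MRS}. As far as we know, all previous algorithms for general hidden subgroups of $S_n$ take time $(n!)^{\Omega(1)}$. This is so even for the special case of the \emph{hidden shift problem}, in which one is given injective functions $f_0,f_1$ with $f_1(a)=f_0(as)$ and must find $s$. Here generic collision finding \cite{BHT} takes about $(n!)^{1/3}$ steps, and a classical algorithm needs $\Omega(\sqrt{n!})$ queries by the birthday argument.

Our main result is that the symmetric groups, too, admit an algorithm with running time $|G|^{o(1)}$. It is proved in Section \ref{sec:algorithm}.

\begin{theorem}[Main result]\label{theo:main}
There is a quantum algorithm which, for $n$ sufficiently large and any integer $1\le k\le n$, takes $n^{O(k)}$ copies of the coset state of an arbitrary subgroup $H\le S_n$ and outputs generators of $H$ with probability at least $1-2^{-n}$. It uses $n^{O(k)}$ qubits and runs in time
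\begin{equation}\label{eq:time}
2^n\,(n!)^{1/(2k)}\,n^{O(k)}.
\end{equation}
The implied constants are absolute.
\end{theorem}

For $k=\lceil\log^2 n\rceil$ the time is $2^{n+o(n)}$, and the number of coset states and qubits is $2^{O(\log^3n)}$. For $k=\lceil1/\varepsilon\rceil$ the time is $O((n!)^{\varepsilon})$, and the number of coset states and qubits is polynomial. No quantum random access memory is assumed.

The same bounds hold for hidden subgroups of every permutation group $G\le S_n$, since left multiplication by a uniformly random permutation turns a coset state in $G$ into a coset state in $S_n$.

The running time is still exponential in $n$. In particular, we obtain nothing new for graph isomorphism itself, which has a classical quasi-polynomial algorithm \cite{Bab}.

\subsection{Quantum sieves and bounds for characters}\label{subsec:sieve}

The obvious candidate for such an algorithm was a direct analogue of Kuperberg's. Let $K=S_n\wr\Z_2\le S_{2n}$, and call the elements of $K$ outside $S_n\times S_n$ \emph{flips}. Testing two rigid structures for isomorphism amounts to deciding whether a hidden subgroup of $K$ is trivial or equal to $\{e,u\}$ for a flip $u$ of order two.

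A \emph{Clebsch--Gordan sieve} \cite[Section 3]{MRS} works as follows. It starts with $\ell$ coset states, each forming a cluster of its own, and measures on each the isotypic component in which it lies. Then it repeatedly merges two clusters and measures the isotypic component of the diagonal action of $K$ on the merged cluster. The choice of the clusters may depend arbitrarily on the past. The record of all choices and observed irreducible representations is the \emph{transcript}, and the answer must be computed from it.

The analysis of these sieves was the motivation for the bound of Rattan and \'Sniady \cite{RS} on the characters of balanced Young diagrams. Moore, Russell and \'Sniady \cite{MRS} deduced from that bound that a successful sieve needs $\ell\ge e^{\Omega(\sqrt n)}$. In Section \ref{sec:sieve} we find the true order of magnitude of $\log\ell$.

\begin{theorem}\label{theo:sieve}
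There is an absolute constant $C$ with the following property. For every $n\ge2$, every flip $u$ of order two and every Clebsch--Gordan sieve on $\ell$ coset states, the total variation distance between the laws of the transcript for $H=\{e\}$ and for $H=\{e,u\}$ is at most
$$\frac{\ell\,e^{C\sqrt n\log n}}{\sqrt{n!}}.$$
\end{theorem}

Since $O(n!)$ coset states suffice, the complexity of sieves is $e^{\Theta(n\log n)}$. They do not improve on the classical exponent $1/2$, whereas Theorem \ref{theo:main} solves the same problem, from the same states, in time $2^{O(n)}$.

The argument of \cite{MRS} shows that a sieve learns nothing until it observes a representation built from two equal Young diagrams. As there are only $e^{O(\sqrt n)}$ diagrams, this does happen after $e^{O(\sqrt n)}$ samples, so sharper character bounds such as \cite{FS} cannot by themselves improve that argument. We estimate instead how little is learned at each step, and show that the dimensions of the observed representations drift upwards. The only character estimate which we need is Roichman's \cite{Roi}.

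\subsection{Orbit superpositions and halving}

The algorithm solves a more general problem: given copies of two states $x,y$ from an orthonormal family permuted by $G$, find $g$ with $gy=x$. This is the translating coset problem of \cite{FIMSS}. That paper introduced a self-reduction along normal subgroups of solvable groups, in which a state is replaced by a superposition over its orbit. Section \ref{sec:products} is an adaptation of their idea.

The group $S_n$ has no useful normal subgroups, but its Young subgroups do. We alternate two steps:
$$S_m\ \longrightarrow\ S_m\times S_m\ \longrightarrow\ S_{2m}.$$
The first step uses orbit superpositions. It squares the number of copies, but the running times for the two factors are added rather than multiplied. The second step is a search through $\binom{2m}{m}$ cosets. It multiplies the time by about $2^m$, but it needs no further copies, because our circuits return their inputs almost undisturbed. Starting from $m=n/k$, we use $n^{O(k)}$ copies, and the searches cost $2^{n/2+n/4+\cdots}\le 2^n$ in total. Replacing $n!$ by $2^{O(n)}$ through an enumeration of subsets has a classical precedent in Luks's algorithm for hypergraph isomorphism \cite{Luks}, which relies on the internal structure of the objects.

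\subsection{Application: isomorphism of states, shifts and polynomials}

Corollary \ref{coro:states} extends the algorithm to arbitrary unitary representations of $S_n$ and to states which are separated rather than orthogonal. This covers the state hidden subgroup problem of \cite{BGW} for $S_n$, and an exact version of the state isomorphism problem studied in \cite{GJMM}. We mention two special cases.

For the hidden shift problem take the states $(n!)^{-1/2}\sum_a\ket a\ket{f_i(a)}$, $i=0,1$. The shift is then found in time $2^{n+o(n)}$. Alagic and Russell \cite{AR} proposed this problem as a basis for symmetric-key cryptography. Their assumption concerns polynomial time and is not refuted, but a secret shift of about $n\log_2n$ bits gives at most $n+o(n)$ bits of security against superposition queries.

Next, let two polynomials in $n$ variables over $\mathbb F_q$, of degree at most $q/2$, be given by arithmetic circuits. To a polynomial $F$ associate the state $q^{-n/2}\sum_z\ket z\ket{F(z)}$. By the Schwartz--Zippel lemma, the states of distinct polynomials have inner product at most $1/2$. Hence one can decide whether the two polynomials differ by a permutation of the variables in time $2^{n+o(n)}$ times a polynomial in the input length.

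\subsection{Open problems}

\subsubsection{Optimality of the running time}
We do not know whether time $2^{o(n)}$ is possible. Such an algorithm would decide the permutation equivalence of binary linear codes of length $n$ in subexponential time. It is also open whether time $2^{O(n)}$ can be reached with polynomially many coset states.

\subsubsection{The exponent for sieves}
The number of coset states needed by a sieve lies between $(n!)^{1/2-o(1)}$ and $O(n!)$. We expect the exponent $1$ to be the right one.

\subsubsection{Groups of Lie type}
Our algorithm depends on the fact that $S_n$ contains long direct products of index $(n!)^{o(1)}$. Is there an algorithm with running time $|G|^{o(1)}$ for all hidden subgroups of $G=\mathrm{PSL}_2(q)$ or $G=\mathrm{GL}_n(2)$?

\section{Generic circuits and decoders}\label{sec:decoders}

In Sections \ref{sec:decoders}--\ref{sec:algorithm} the integer $n$ is large, all groups are subgroups of $S_n$, and
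$$\eta=2^{-n^2}.$$
The letter $Q$ stands for a power of $n$ with an absolute exponent, which may change from one occurrence to the next. We allow arbitrary gates on one or two qubits. Approximating each of our gates to within $\eta$ over a fixed universal set costs only a factor $Q$, by the Solovay--Kitaev theorem.

A \emph{generic circuit} for a group $G$ acts on qubits and on a number of \emph{object registers}. It has three kinds of gates:
\begin{itemize}
\item gates on one or two qubits;
\item the exchange of two object registers, controlled by a qubit;
\item the action of a fixed $g\in G$ on an object register, controlled by a qubit.
\end{itemize}
Any unitary representation $\mathcal H$ of $G$ may serve as the common state space of the object registers. The following property holds for each gate, and hence for each generic circuit.

\smallskip
\noindent\emph{Naturality.} If $\mathcal H\to\mathcal H'$ is a $G$-equivariant isometry, then applying it to all object registers intertwines the circuit run on $\mathcal H$ with the circuit run on $\mathcal H'$.
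\smallskip

We may therefore analyze a circuit on the permutation representation $\C[X]$ of a finite $G$-set $X$, and then use it on any orthonormal family of states permuted by $G$. We write $\ket{x^t}=\ket x^{\otimes t}$ for $x\in X$. A permutation $g\in S_m$ stored in qubits can be applied to an object register with $Q$ gates, by factoring it into transpositions.

Let $I$ be an isometry defined on a subspace $\mathcal L$ of the state space. A circuit $T$ \emph{implements $I$ with error $\varepsilon$} if the restriction of $T-I$ to $\mathcal L$ has operator norm at most $\varepsilon$. In this case $T^{-1}$ implements $I^{-1}$ on $I\mathcal L$ with the same error, and additional idle registers do not change the error. By the triangle inequality, \emph{errors add}: if in an ideal computation every subroutine receives a vector from its domain, tensored with the other registers, then replacing the subroutines by their implementations causes at most the sum of their errors. Work qubits, which begin and ideally end in the state $\ket0$, are omitted from the notation and are reused in successive calls.

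A \emph{$(t,s,\varepsilon)$-decoder} for $G$ is a generic circuit with $2t$ object registers and at most $s$ gates which has the following property. For every finite $G$-set $X$ there is a function $c\colon X\times X\to G\cup\{\perp\}$, with
$$c(x,y)\,y=x\quad\text{if }y\in Gx,\qquad c(x,y)={\perp}\quad\text{otherwise},$$
such that the circuit implements
\begin{equation}\label{eq:decoder}
\ket{x^t}\ket{y^t}\ket z\longmapsto\ket{x^t}\ket{y^t}\ket{z\oplus c(x,y)}
\end{equation}
with error $\varepsilon$ on the span of all the vectors on the left. Here permutations and $\perp$ are encoded as bit strings. Notice that \eqref{eq:decoder} leaves the object registers unchanged.

\begin{lemma}\label{lem:trivial}
The trivial group has a $(t_0,Q,\eta)$-decoder with $t_0=2n^2+4$.
\end{lemma}

\begin{proof}
Put $t=t_0$. For each $i\le t$ perform a swap test on the $i$-th copy of $x$ and the $i$-th copy of $y$. That is, apply a Hadamard gate to a new qubit, use this qubit to control the exchange, and apply a Hadamard gate again. Add $e$ to the output if all $t$ test qubits are zero, and add $\perp$ otherwise. Then undo the tests.

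For $x=y$ there is no error. For $x\ne y$ the component on which all test qubits are zero is
$$\left(\frac{\ket x\ket y+\ket y\ket x}{2}\right)^{\otimes t}.$$
It has norm $2^{-t/2}$, and these vectors are orthogonal for distinct unordered pairs $\{x,y\}$. The error is therefore at most $2\sqrt2\cdot2^{-t/2}\le\eta$.
\end{proof}

\begin{lemma}\label{lem:search}
Let $A\le S_m$ be either the trivial group or a Young subgroup $S_a\times S_b$ with $a+b=m$, and let $N$ be its index. If $A$ has a $(t,s,\varepsilon)$-decoder, then $S_m$ has a
$$\big(t,\ Q\sqrt N(s+t),\ Q\sqrt N\varepsilon+\eta\big)\text{-decoder}$$
which uses at most $Q$ additional qubits.
\end{lemma}

\begin{proof}
Write $S_m=Ar_1\cup\dots\cup Ar_N$, with $r_i$ computable from $i$ in polynomial time. Such representatives are given by the lexicographic enumeration of permutations or of $a$-element subsets. Let $c$ be the function computed by the decoder for $A$, and call $i$ \emph{marked} if $c(x,r_iy)\ne{\perp}$. A marked index exists if and only if $y\in S_mx$. Define $c'(x,y)=c(x,r_iy)\,r_i$ for the least marked $i$, and $c'(x,y)={\perp}$ if there is none.

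Suppose first that the decoder for $A$ is exact. Apply $r_i$ to all copies of $y$, call the decoder, and apply $r_i^{-1}$. This answers a quantum query to the function $i\mapsto c(x,r_iy)$, with $s+Qt$ gates, and restores the object registers. Grover's search \cite{BBHT} decides with $O(\sqrt N)$ queries and bounded error whether a given interval contains a marked index. By repetition and binary search, $Q$ runs of it compute $c'(x,y)$ with failure probability at most $\eta^2/4$. Only $Q$ qubits are measured in total, so deferring the measurements gives a unitary procedure with $Q$ additional qubits.

Run this procedure, add its result to the output, and run it backwards. The resulting operator is block diagonal with respect to $(x,y)$. On each block it differs from the required map by at most twice the norm of the failing component, that is by at most $\eta$. Replacing the $Q\sqrt N$ exact calls by the actual decoder adds at most $Q\sqrt N\varepsilon$ to the error.
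\end{proof}

\section{Orbit superpositions and direct products}\label{sec:products}

Fix $t$. For an orbit $O$ of a group $A$ on a finite set $X$ let
$$\ket{\Phi_O}=\frac1{\sqrt{|O|}}\sum_{y\in O}\ket{y^t}.$$
These vectors are orthonormal. Let $A_x$ be the stabilizer of $x$, and let $\ket{A_x}$ be the uniform superposition of its elements, stored in qubits.

\begin{lemma}\label{lem:orbit}
If $A=S_a$ has a $(t,s,\varepsilon)$-decoder, then there is a generic circuit for $A$, with at most $2s+Qt$ gates and $Q$ additional qubits, which for every finite $A$-set implements
$$\ket{x^t}\ket{x^t}\ket0\longmapsto\ket{x^t}\ket{\Phi_{Ax}}\ket{A_x}$$
with error $2\varepsilon$.
\end{lemma}

\begin{proof}
Prepare the uniform superposition of all $g\in A$ in the last register, and apply $g$ to the second group of $t$ object registers. This gives
$$\frac1{\sqrt{|A|}}\sum_{g\in A}\ket{x^t}\ket{(gx)^t}\ket g.$$
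Use the decoder to write $c=c(x,gx)$ into a work register. Replace $g$ by $cg$, and erase $c$ by a second call of the decoder. The erasure is possible because $c$ depends only on the object registers.

For each $y\in Ax$, left multiplication by $c(x,y)$ maps $\{g:gx=y\}$ bijectively onto $A_x$. Hence $g\mapsto(gx,\,c(x,gx)g)$ is a bijection from $A$ to $Ax\times A_x$, and the final state is the one claimed.
\end{proof}

The point of the next proposition is that the number of gates is linear in $s$.

\begin{proposition}\label{prop:product}
If $A=S_a$ and $B=S_b$ have $(t,s,\varepsilon)$-decoders, then $A\times B$ has a $(2t^2,\,Qt^2s,\,20t\varepsilon)$-decoder which uses at most $Qt$ additional qubits.
\end{proposition}

\begin{proof}
Let $X$ be a finite $(A\times B)$-set and let $Y$ be the set of its $A$-orbits. The group $B$ acts on $Y$, and the diagonal action of $\beta\in B$ sends $\ket{\Phi_O}$ to $\ket{\Phi_{\beta O}}$. Thus $\ket O\mapsto\ket{\Phi_O}$ is a $B$-equivariant isometry from $\C[Y]$ to $\C[X]^{\otimes t}$.

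In the decoder for $B$, replace each object register by a block of $t$ registers, and each exchange or action gate by the corresponding $t$ gates. By naturality, the new circuit is a decoder with error $\varepsilon$ for the family $(\Phi_O)_{O\in Y}$. It has at most $ts$ gates.

Given $2t^2$ copies of each of $x$ and $y$, we proceed as follows.
\begin{enumerate}
\item Apply Lemma \ref{lem:orbit} to $t$ disjoint groups of $2t$ copies of $x$, and likewise for $y$. This produces $t$ blocks in the state $\Phi_{Ax}$ and $t$ blocks in the state $\Phi_{Ay}$.
\item Run the modified decoder for $B$ on these blocks. It leaves them unchanged, and writes either an element $\beta\in B$ with $\beta Ay=Ax$, or $\perp$. The latter happens exactly when $y\notin(A\times B)x$.
\item Undo step (1).
\item Apply $\beta$ to $t$ copies of $y$, doing nothing in the case of $\perp$. Run the decoder for $A$ on $t$ copies of $x$ and these registers. If step (2) found $\beta$, this writes $\alpha\in A$ with $\alpha\beta y=x$.
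\item Add $\alpha\beta$, or $\perp$, to the output. Then undo steps (1)--(4).
\end{enumerate}
In the ideal computation every subroutine, including the inverses in steps (3) and (5), receives a vector from its domain. This is clear for each pair $(x,y)$, and follows for superpositions by linearity. We use the circuit of Lemma \ref{lem:orbit} or its inverse $8t$ times, and make four further calls of decoders. So the error is at most $(16t+4)\varepsilon\le20t\varepsilon$, and the number of gates is at most $8t(2s+Qt)+2ts+2s+Qt$. Apart from $Q$ work qubits, the only new qubits are the $2t$ registers holding $\ket{A_x}$ and $\ket{A_y}$.
\end{proof}

\section{The algorithm}\label{sec:algorithm}

\begin{theorem}\label{theo:decoder}
For every integer $1\le k\le n$ the group $S_n$ has an explicit $(t,s,\varepsilon)$-decoder using $n^{O(k)}$ qubits, with
$$t=n^{O(k)},\qquad s\le2^n(n!)^{1/(2k)}n^{O(k)},\qquad\varepsilon\le2^{-n^2/2}.$$
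\end{theorem}

\begin{proof}
Let $d=\lceil\log_2k\rceil$ and $m_i=\lceil n2^{i-d}\rceil$ for $0\le i\le d$. Then $m_d=n$ and $m_i=\lceil m_{i+1}/2\rceil$. Take $t_0$ from Lemma \ref{lem:trivial}, fix a sufficiently large power $Q$ of $n$, and define
$$t_{i+1}=2t_i^2,\qquad s_0=Q\sqrt{m_0!},\qquad s_{i+1}=Q\,2^{m_{i+1}/2}\,t_i^2\,s_i.$$
We claim that $S_m$ has a $(t_i,s_i,\eta s_i)$-decoder for every $m\le m_i$.

For $i=0$ this follows from Lemmas \ref{lem:trivial} and \ref{lem:search}. For the inductive step let $m\le m_{i+1}$ and write $m=a+b$ with $0\le a,b\le m_i$. Proposition \ref{prop:product} gives a decoder for $S_a\times S_b$. This subgroup has index at most $2^{m_{i+1}}$, so Lemma \ref{lem:search} gives a decoder for $S_m$ with the claimed parameters.

Since $2t_i=(2t_0)^{2^i}$ and $2^d\le2k$, both $t_d$ and $\prod_{i<d}t_i^2$ are $n^{O(k)}$. So is the number of qubits, which grows by at most $Qt_i$ in the step from $i$ to $i+1$. Moreover
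$$\frac{m_1+\dots+m_d}{2}\le n+d,\qquad m_0!\le n\,\lfloor n/k\rfloor!\le n\,(n!)^{1/k}.$$
This gives the bound on $s=s_d$. Finally $s_d\le n^{O(n)}$, hence $\eta s_d\le2^{-n^2/2}$ for large $n$.
\end{proof}

Decoders work with pure states, while coset states are mixed. Let $V=\C[S_n]$ with the action $U$, let $M=\C[S_n/H]$ with the trivial action, and put
$$\psi_H=\frac1{\sqrt{n!}}\sum_{a\in S_n}\ket a\ket{aH}\in V\otimes M.$$
The partial trace of this state over $M$ is $\rho_H$. The inner product $\langle\psi_H,U_g\psi_H\rangle$ equals $1$ for $g\in H$ and $0$ otherwise. Therefore the orbit of $\psi_H$ is an orthonormal family, and the stabilizer of $\psi_H$ is $H$. The next lemma shows that a generic circuit does not need the factor $M$. It is an elementary relative of the random purification of Tang, Wright and Zhandry \cite{TWZ}.

\begin{lemma}\label{lem:coset}
Suppose that a generic circuit for $S_n$ with $\ell$ object registers and $s$ gates is run on $\psi_H^{\otimes\ell}$, and that its qubits are then measured. The outcome can be sampled exactly from $\ell$ copies of $\rho_H$, with $(s+1)(n\ell)^{O(1)}$ ordinary gates and $(n\ell)^{O(1)}$ qubits besides those of the circuit.
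\end{lemma}

\begin{proof}
Consider the circuit with object space $V\otimes M$, where $M$ is now any space with trivial action. For $\pi\in S_\ell$ let $\pi_V$ and $\pi_M$ be the permutations of the factors of $V^{\otimes\ell}$ and $M^{\otimes\ell}$. The gates act on $M^{\otimes\ell}$ only through the operators $\pi_M$. Hence the probability of a given outcome on an input density matrix $\Omega$ has the form
$$\sum_{\pi\in S_\ell}\Tr\big[(E_\pi\otimes\pi_M)\,\Omega\big],$$
where the operators $E_\pi$ on $V^{\otimes\ell}$ do not depend on $M$. Call $\Omega$ \emph{symmetric} if $(\pi_V\otimes\pi_M)\Omega=\Omega$ for all $\pi$. For symmetric $\Omega$ the sum equals $\sum_\pi\Tr[(E_\pi\pi_V^{-1}\otimes1)\Omega]$, so it depends only on the partial trace of $\Omega$ over $M^{\otimes\ell}$.

The state $\psi_H^{\otimes\ell}$ is symmetric, with partial trace $\rho_H^{\otimes\ell}$. To obtain another such state, take $M=\C^\ell$ and apply to $\rho_H^{\otimes\ell}$ the isometry
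$$v\longmapsto\frac1{\sqrt{\ell!}}\sum_{\pi\in S_\ell}\pi_Vv\otimes\pi_M\ket{1,2,\dots,\ell}.$$
The result is symmetric. Its partial trace is $\rho_H^{\otimes\ell}$, because the vectors $\pi_M\ket{1,\dots,\ell}$ are orthonormal and $\pi_V$ commutes with $\rho_H^{\otimes\ell}$. The isometry takes $(n\ell)^{O(1)}$ gates: prepare the uniform superposition of all orderings of the labels $1,\dots,\ell$, and permute the factors of $V^{\otimes\ell}$ accordingly. Each gate of the generic circuit on $V\otimes\C^\ell$ also takes $(n\ell)^{O(1)}$ ordinary gates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Use the decoder of Theorem \ref{theo:decoder} in Lemma \ref{lem:orbit}, with $A=S_n$, and run the resulting circuit on $2t$ copies of $\psi_H$. By naturality, its last register ideally holds the uniform superposition of the elements of $H$. Measuring it gives a uniformly random element of $H$. We do this $n^2$ times, on separate copies, and output the results.

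As long as the elements found so far generate a proper subgroup of $H$, the next one enlarges that subgroup with probability at least $1/2$. At most $\log_2n!$ enlargements are possible. By Hoeffding's inequality the ideal algorithm fails with probability at most $e^{-n^2/8}$ for large $n$. The errors of the circuits add at most $4n^2\,2^{-n^2/2}$ to this probability. By Lemma \ref{lem:coset} with $\ell=2tn^2=n^{O(k)}$, the same output can be obtained from $\ell$ coset states, with $n^{O(k)}$ qubits and in time \eqref{eq:time}.
\end{proof}

\begin{corollary}\label{coro:states}
Let $\phi,\psi$ be unit vectors in a unitary representation of $S_n$, and let $0<\delta\le1$. Suppose that any two distinct vectors in $X=S_n\phi\cup S_n\psi$ have inner product of absolute value at most $1-\delta$. Then, with probability at least $1-2^{-n}$, one can find generators of the stabilizer of $\psi$, and find $g$ with $g\phi=\psi$ or report that there is none. This takes $\delta^{-1}n^{O(k)}$ copies of $\phi$ and $\psi$ and a generic circuit with $\delta^{-1}2^n(n!)^{1/(2k)}n^{O(k)}$ gates.
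\end{corollary}

\begin{proof}
Let $r=\lceil n^2/\delta\rceil$. The linear map $L\colon\ket x\mapsto x^{\otimes r}$ on $\C[X]$ is equivariant, and $\|L^*L-1\|\le\gamma$ with $\gamma=2\,n!\,e^{-n^2}$. Hence $J=L(L^*L)^{-1/2}$ is an equivariant isometry with $\|J-L\|\le\gamma$. Run the decoder, and the circuit from the preceding proof, on blocks of $r$ registers. By naturality they work on the orthonormal family $(J\ket x)_{x\in X}$. There are $n^{O(k)}$ blocks, so the use of the inputs $L\ket x$ instead of $J\ket x$ adds only $n^{O(k)}\gamma=e^{-n^2+O(n\log n)}$ to the error.
\end{proof}

\section{Lower bound for quantum sieves}\label{sec:sieve}

We return to $K=S_n\wr\Z_2$ and fix a flip $u$ of order two. By enlarging the constant in Theorem \ref{theo:sieve} we may assume that $n$ is large.

For an irreducible representation $\sigma$ on a space $V_\sigma$ of dimension $d_\sigma$, write $\chi^\sigma(g)=\Tr\sigma(g)/d_\sigma$. We use the same notation for Young diagrams. For representations of $K$ put
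$$w(\sigma)=\frac{\sqrt{|K|}}{d_\sigma}\ge1,\qquad W(\sigma)=w(\sigma)^{3/2}.$$
Thus $\sigma$ has Plancherel probability $w(\sigma)^{-2}$, and $\sum_g|\chi^\sigma(g)|^2=w(\sigma)^2$. If $\sigma$ has multiplicity $c_\sigma$ in $\sigma_1\otimes\sigma_2$, let
$$P(\sigma)=\frac{c_\sigma d_\sigma}{d_{\sigma_1}d_{\sigma_2}}.$$
This is a probability distribution, and we write $\E_P$ for its expectation. We abbreviate $w_i=w(\sigma_i)$ and $W_i=W(\sigma_i)$.

\subsection{Dimensions in tensor products}

Each irreducible representation $\sigma$ of $K$ comes from a pair of Young diagrams $\lambda,\mu$ with $n$ boxes, and on $S_n\times S_n$ it satisfies
\begin{equation}\label{eq:nonflip}
\chi^\sigma(\alpha,\beta)=\tfrac12\big(\chi^\lambda(\alpha)\chi^\mu(\beta)+\chi^\mu(\alpha)\chi^\lambda(\beta)\big).
\end{equation}
For $\lambda\ne\mu$ there is one such representation. It has dimension $2d_\lambda d_\mu$ and its character vanishes on flips. For $\lambda=\mu$ there are two. They have dimension $d_\lambda^2$ and their traces on flips are at most $d_\lambda$ in absolute value; see \cite[Section 5]{MRS}. In both cases
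\begin{equation}\label{eq:flip}
|\chi^\sigma(g)|^2\le\frac1{d_\sigma}\le\frac{w(\sigma)}{n!}\qquad\text{for every flip }g.
\end{equation}
The number $\kappa$ of irreducible representations of $K$ is $e^{O(\sqrt n)}$.

Let $|\pi|$ be the least number of transpositions with product $\pi$. Roichman \cite{Roi} proved that there are absolute constants $0<q_0<1$ and $b>0$ such that, for $n>4$,
\begin{equation}\label{eq:roichman}
|\chi^\lambda(\pi)|\le\max\left(\frac{\lambda_1}{n},\frac{\lambda_1'}{n},q_0\right)^{b|\pi|},
\end{equation}
where $\lambda_1$ and $\lambda_1'$ are the lengths of the first row and column.

We call $\sigma$ \emph{large} if $W(\sigma)\le\sqrt{n!}$, that is if $w(\sigma)\le(n!)^{1/3}$.

\begin{lemma}\label{lem:drift}
There is $R=e^{O(\sqrt n\log n)}$, depending only on $n$, such that whenever $\sigma_2$ is large,
$$\E_PW\le\tfrac14W_1+R.$$
\end{lemma}

\begin{proof}
Let $\sigma_2$ come from $\lambda,\mu$. Then $2d_\lambda d_\mu\ge(n!)^{2/3}$ and $d_\mu\le\sqrt{n!}$, so $d_\lambda\ge\frac12(n!)^{1/6}$. Choosing first the entries of the first row of a standard tableau shows that $d_\lambda\le2^n\sqrt{(n-\lambda_1)!}$. Hence $\lambda_1\le3n/4$ for large $n$, and the same holds for $\lambda_1',\mu_1,\mu_1'$. By \eqref{eq:nonflip} and \eqref{eq:roichman} we get $|\chi^{\sigma_2}(\alpha,\beta)|\le q^{|\alpha|+|\beta|}$ for an absolute $q<1$. On flips, \eqref{eq:flip} gives $|\chi^{\sigma_2}|\le(n!)^{-1/3}$.

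Put $\theta=(2^9\kappa^3)^{-1/2}$ and choose an integer $r=O(\sqrt n)$ with $q^r\le\theta$. Then $|\chi^{\sigma_2}|\le\theta$ outside the set of pairs with $|\alpha|+|\beta|\le r$, which has at most $n^{2r}$ elements. Since $\chi^{\sigma_1}\chi^{\sigma_2}=\sum_\sigma P(\sigma)\chi^\sigma$, the Cauchy--Schwarz inequality and orthogonality of characters give
$$(\E_Pw)^2\le\kappa\sum_\sigma P(\sigma)^2w(\sigma)^2=\kappa\sum_{g\in K}|\chi^{\sigma_1}(g)\chi^{\sigma_2}(g)|^2\le\kappa\,(n^{2r}+\theta^2w_1^2).$$

The number $c_\sigma$ is also the multiplicity of $\sigma_1$ in $\sigma\otimes\sigma_2^*$, so $c_\sigma\le d_\sigma d_{\sigma_2}/d_{\sigma_1}$. This says that $P(\sigma)w(\sigma)^2\le w_1^2$, and therefore $\E_Pw^2\le\kappa w_1^2$. By the Cauchy--Schwarz inequality again,
$$(\E_PW)^4\le(\E_Pw)^2(\E_Pw^2)^2\le\kappa^3w_1^4(n^{2r}+\theta^2w_1^2)\le2^{-8}\max\left(w_1,\frac{n^r}\theta\right)^6.$$
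The lemma follows with $R=(n^r/\theta)^{3/2}$.
\end{proof}

\subsection{One step of the sieve}

A cluster with observed representation $\sigma$ lies in the tensor product of $V_\sigma$ and a multiplicity space. All later measurements are linear combinations of diagonal actions of $K$ on unions of clusters. They act trivially on the multiplicity space, which we may therefore trace out. Given the transcript, each cluster is then described by a density matrix on $V_\sigma$, and the joint state is their product.

In this description a merge is a quantum channel $\mathcal C$. It sends an operator $Y$ on $V_{\sigma_1}\otimes V_{\sigma_2}$ to the direct sum of the operators $Y_\sigma$ on $V_\sigma$ which are determined by
\begin{equation}\label{eq:channel}
\sum_\sigma\Tr\big[Y_\sigma\,\sigma(g)\big]=\Tr\big[Y\,(\sigma_1(g)\otimes\sigma_2(g))\big]\qquad(g\in K).
\end{equation}

For $H=\{e\}$ all cluster states are maximally mixed. The initial observations follow the Plancherel measure, and the result of each merge has the law $P$. For $H=\{e,u\}$ the initial measurement turns $\rho_H$ into
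$$\bigoplus_\sigma w(\sigma)^{-2}\omega_\sigma,\qquad\text{where }\omega_\sigma=\frac{1+\sigma(u)}{d_\sigma}.$$
Write $\omega_\sigma=(1+\chi^\sigma(u))\,\hat\omega_\sigma$ with $\hat\omega_\sigma$ a density matrix, chosen arbitrarily if $\omega_\sigma=0$. By \eqref{eq:flip}, in the trace norm,
\begin{equation}\label{eq:normalize}
\|\omega_\sigma-\hat\omega_\sigma\|_1=|\chi^\sigma(u)|\le\frac{W(\sigma)}{\sqrt{n!}}.
\end{equation}
A merge nearly preserves the family of states $\hat\omega_\sigma$, and its result has nearly the same law as for the trivial subgroup.

\begin{lemma}\label{lem:step}
For all irreducible $\sigma_1,\sigma_2$,
$$\Big\|\mathcal C(\hat\omega_{\sigma_1}\otimes\hat\omega_{\sigma_2})-\bigoplus_\sigma P(\sigma)\hat\omega_\sigma\Big\|_1\le\frac{4W_1+4W_2+\E_PW}{\sqrt{n!}}.$$
\end{lemma}

\begin{proof}
By \eqref{eq:normalize} and $|\chi^{\sigma_i}(u)|\le1$, removing all hats changes the left-hand side by at most $(2W_1+2W_2+\E_PW)/\sqrt{n!}$. Now expand
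$$\omega_{\sigma_1}\otimes\omega_{\sigma_2}=\frac{1+\sigma_1(u)\otimes\sigma_2(u)}{d_{\sigma_1}d_{\sigma_2}}+\frac{\sigma_1(u)\otimes1}{d_{\sigma_1}d_{\sigma_2}}+\frac{1\otimes\sigma_2(u)}{d_{\sigma_1}d_{\sigma_2}}.$$
The first term is sent exactly to $\bigoplus_\sigma P(\sigma)\omega_\sigma$. Let $Y$ be the second term. In terms of the Hilbert--Schmidt norm we have $\|Y_\sigma\|_1\le\sqrt{d_\sigma}\,\|Y_\sigma\|_2$. Use the Cauchy--Schwarz inequality with $\sum_\sigma d_\sigma^2=|K|$, and then Schur orthogonality in \eqref{eq:channel}. This gives
$$\Big(\sum_\sigma\|Y_\sigma\|_1\Big)^2\le\sum_\sigma\frac{|K|}{d_\sigma}\|Y_\sigma\|_2^2=\sum_{g\in K}|\chi^{\sigma_1}(ug)\,\chi^{\sigma_2}(g)|^2.$$
Exactly one of $g$ and $ug$ is a flip. By \eqref{eq:flip} the last sum is at most
$$\frac{w_1w_2^2+w_2w_1^2}{n!}\le\frac{w_1^3+w_2^3}{n!}\le\frac{(W_1+W_2)^2}{n!}.$$
So the second term contributes at most $(W_1+W_2)/\sqrt{n!}$, and by symmetry so does the third.
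\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sieve}]
By conditioning on its random choices we may assume that the selection rule is deterministic. Consider the \emph{stopped} sieve, which makes all $\ell$ initial measurements, but makes no further merge once it has observed a representation that is not large. Let $Z$ be the sum of $W(\sigma)$ over all its observations. Below, $\E$ refers to the case $H=\{e\}$.

Each initial observation contributes $\sum_\sigma w(\sigma)^{-1/2}\le\kappa$ to $\E Z$. There are fewer than $\ell$ merges, their inputs are large, and each cluster is an input at most once. Lemma \ref{lem:drift} gives $\E Z\le\ell\kappa+\frac14\E Z+\ell R$, hence
\begin{equation}\label{eq:Z}
\E Z\le2\ell(\kappa+R).
\end{equation}

Let $\Omega_j$ be the joint state of the transcript and the clusters after $j$ steps of the stopped sieve for $H=\{e,u\}$, where steps after the end do nothing. Then $\Omega_j=\Lambda_j(\Omega_{j-1})$ for a channel $\Lambda_j$. Define a comparison state $\Omega_j'$ by drawing the transcript from its law for $H=\{e\}$ and putting each current cluster of type $\sigma$ in the state $\hat\omega_\sigma$. Channels do not increase the trace norm, so
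$$\|\Omega_{\ell-1}-\Omega'_{\ell-1}\|_1\le\|\Omega_0-\Omega_0'\|_1+\sum_{j=1}^{\ell-1}\|\Lambda_j(\Omega'_{j-1})-\Omega'_j\|_1\le\frac{5\,\E Z}{\sqrt{n!}}.$$
In the last inequality we applied \eqref{eq:normalize} to the initial measurements and Lemma \ref{lem:step} to the merges. Each cluster is counted with weight $1$ when it is created, and with weight $4$ if it is later used as an input.

Thus the two laws of the stopped transcript are at total variation distance at most $\frac52\E Z/\sqrt{n!}$. A representation which is not large forces $Z>\sqrt{n!}$, so for $H=\{e\}$ one is observed with probability at most $\E Z/\sqrt{n!}$. When none is observed, the stopped and the original sieve agree. It follows that the probability of any set of transcripts of the original sieve for $H=\{e\}$ exceeds its probability for $H=\{e,u\}$ by at most $\frac72\E Z/\sqrt{n!}$. Together with \eqref{eq:Z} this proves the theorem.
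\end{proof}

It remains to justify the upper bound quoted in Section \ref{subsec:sieve}. The flips of order two form one conjugacy class, of size $n!$, so $\chi^\sigma(u)$ does not depend on the choice of $u$. Evaluate it on the result $\sigma$ of an initial measurement. By column orthogonality, for $H=\{e\}$ it has mean $0$ and variance $1/n!$. For $H=\{e,u\}$ the law of $\sigma$ is multiplied by $1+\chi^\sigma(u)$, so the mean is $1/n!$ and the variance is at most $2/n!$. By Chebyshev's inequality, $O(n!)$ coset states distinguish the two cases without any merges.

\end{document}
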